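\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\F{\mathbb{F}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}
\newcommand{\bPic}{\mathbf{Pic}}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\mc}{\mathcal}
\newcommand{\on}{\operatorname}

\title{On supersingular direct summands of products of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every supersingular abelian variety over $\overline{\mathbb{F}}_p$ is a direct summand of a product of Jacobians. The same holds over $\mathbb{F}_{q^2}$ for every abelian variety with Frobenius endomorphism $-q$. As a consequence, these varieties satisfy the integral Tate conjecture for $1$-cycles, including its crystalline part, and their Fourier transform is integral. The results are unconditional and hold in every dimension and for every $p$. They settle the supersingular case of a problem of Scavia and Suzuki over $\overline{\mathbb{F}}_p$.
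\end{abstract}

\maketitle

\section{Introduction}

Which abelian varieties are direct summands of products of Jacobians? Up to isogeny, all of them are. Over $\mathbb{C}$, Beckmann--de Gaay Fortman \cite{BdGF} and Voisin \cite{Voi} linked the question to the integral Hodge conjecture for $1$-cycles. Engel--de Gaay Fortman--Schreieder \cite{EdGFS} then showed that a very general principally polarized abelian variety of dimension $g\geq 4$ is not such a summand. By Engel--Schreieder \cite{ES}, there is an obstruction at every prime up to $g/2$.

Now let $X$ be an abelian variety of dimension $g$ over a finite field $\F$ of characteristic $p$. Following Scavia--Suzuki \cite{SS}, the \emph{integral Tate conjecture for $1$-cycles} on $X$ is the surjectivity of the cycle maps
\begin{align}
CH_1(X)\otimes\Z_\ell&\to H^{2g-2}(X_{\ov{\F}},\Z_\ell(g-1))^{\on{Gal}(\ov{\F}/\F)}\qquad(\ell\neq p),\notag\\
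CH_1(X)\otimes\Z_p&\to H^{2g-2}(X/W(\F))^{F=p^{g-1}}.\label{eq:crys}
\end{align}
A class in a rational Chow group is \emph{integral} if it comes from the Chow group with integer coefficients. We write $\mc{P}$ for the Poincar\'e bundle on $X\times\wh{X}$.

\begin{thm}[{Scavia--Suzuki \cite[Theorems 5.2 and 5.3]{SS}}]\label{thm:SS}
For an abelian variety $X$ over a finite field, consider the following properties.
\begin{enumerate}
\item $X$ is a direct summand of a product of Jacobians.
\item $\ch(\mc{P})\in CH^*(X\times\wh{X})_\Q$ is integral.
\item $X$ satisfies the integral Tate conjecture for $1$-cycles.
\end{enumerate}
Then $(1)\Leftrightarrow(2)\Rightarrow(3)$. If $X$ has a principal polarization, all three are equivalent.
\end{thm}

Whether these properties always hold is left open in \cite{SS}. Over $\ov{\F}_p$ and away from $p$, they follow from the Tate conjecture for surfaces by a theorem of Schoen \cite{Sch}; see \cite[Corollary 1.6]{SS}. That theorem gives no information at $p$. Neither do the divided powers on \'etale Chow groups constructed by Kahn \cite{Kahn}. The Tate conjecture for abelian varieties over finite fields, recently obtained in \cite{OAI}, is a statement with rational coefficients.

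For supersingular abelian varieties over $\ov{\F}_p$, the whole problem lies at $p$. At other primes they cannot be told apart from powers of an elliptic curve, but their Dieudonn\'e modules have moduli: the supersingular locus of $\mc{A}_g$ has dimension $\lfloor g^2/4\rfloor$, which for large $g$ far exceeds that of the Torelli locus. Moreover, their prime-to-$p$ Hecke orbits are finite, so the density arguments of \cite{BdGF} do not apply.

\subsection{Main result}
An abelian variety over $\F_{q^2}$ is called \emph{maximal} if its Frobenius endomorphism is $-q$.

\begin{thm}\label{thm:main}
Let $p$ be a prime and let $q$ be a power of $p$.
\begin{enumerate}
\item Every maximal abelian variety over $\F_{q^2}$ is a direct summand of a product of Jacobians over $\F_{q^2}$.
\item Every supersingular abelian variety over $\ov{\F}_p$ is a direct summand of a product of Jacobians.
\end{enumerate}
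\end{thm}

The closest earlier results at $p$ concern torsion subgroups. Pries--Ulmer \cite{PU} proved that every $BT_1$ group scheme is a direct factor of the $p$-torsion of a Jacobian. Achter--Casalaina-Martin \cite[Lemma 7.3]{ACM} proved the analogue for $X[p^n]$ when $X$ is principally polarized of dimension $g<p$, so that $(g-1)!$ is prime to $p$. Theorem \ref{thm:main} splits off $X$ itself, for all $p$ and $g$.

The proof is by induction on the dimension and has a geometric and an arithmetic part. In the geometric part, we construct a curve $C$ such that a piece of the $p$-divisible group of $J(C)$ agrees with a prescribed supersingular $p$-divisible group to high order. Such a piece need not come from an abelian subvariety. We arrange, however, that the group scheme $\mu_{q+1}$ acts on $C$, and that all of the piece except one copy of each primitive character is already accounted for by a supersingular subvariety. Over an odd degree extension of $\F_q$, Frobenius exchanges each character with its inverse. This determines its eigenvalues on the remaining part, which is therefore also the $p$-divisible group of a supersingular abelian variety.

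This last step is special to the supersingular case. The problem for arbitrary abelian varieties over finite fields is not settled here.

\subsection{Applications to cycles and curves}

\begin{cor}\label{cor:tate}
Let $X$ be a maximal abelian variety over $\F_{q^2}$ or a supersingular abelian variety over $\ov{\F}_p$.
\begin{enumerate}
\item The integral Tate conjecture for $1$-cycles holds for $X$. In particular, \eqref{eq:crys} is surjective.
\item The class $\ch(\mc{P})$ is integral, and so is $c_1(L)^i/i!$ for every line bundle $L$ on $X$ and every $i\geq 0$.
\end{enumerate}
\end{cor}

Thus all minimal classes $\theta^i/i!$ are algebraic on these varieties, in contrast with \cite{EdGFS,ES}. At $p$ one curve suffices, and the complementary factor can be made ordinary.

\begin{cor}\label{cor:curve}
Let $X$ be a principally polarized supersingular abelian variety over $\ov{\F}_p$. There exist a smooth projective connected curve $C$, an ordinary abelian variety $B$, and an isogeny $J(C)\to X\times B$ of degree prime to $p$.
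\end{cor}

\subsection{Structure of the paper}
Section \ref{sec:prelim} treats a class of CM abelian varieties and gives a criterion for extending homomorphisms. In Section \ref{sec:exact}, we determine the exact differential forms, twisted by a torsion line bundle, on a general curve of large degree in a surface. We use this in Section \ref{sec:infinitesimal} to extend factorizations through Jacobians to infinitesimal thickenings. Section \ref{sec:proof} contains the induction and the proofs of the corollaries.

\subsection{Notation}
All ground fields are algebraic over $\F_p$. Unless it is called nodal, a \emph{curve} is smooth and projective, but possibly disconnected. We set $J(C)=\bPic^0_C$ and identify it with its dual. A \emph{Jacobian} is $J(C)$ for a geometrically connected curve $C$. Dieudonn\'e modules $M(-)$ are contravariant. By \emph{Tate's theorem} we mean the equality $\Hom(X,Y)\otimes\Z_\ell=\Hom(X[\ell^\infty],Y[\ell^\infty])$ for abelian varieties over a finite field and any prime $\ell$, including $p$ \cite{Tate,WM}.

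For a commutative group scheme $P$ and an abelian variety $X$, let $I(P,X)\subset\Hom(P,X)$ be the subgroup of homomorphisms that factor through $J(C)$ for some curve $C$. We say that $X$ \emph{satisfies} $(J_\ell)$ if $I(X,X)$ contains an integer prime to $\ell$. This property passes to products and direct summands, and it is invariant under isogenies of degree prime to $\ell$.

If $C$ is a curve over a finite extension of the ground field, the Weil restriction of $J(C)$ is $\bPic^0$ of $C$ viewed over the ground field. Hence traces along finite field extensions preserve the groups $I(P,X)$. Over a finite field, Weil restrictions of Jacobians are direct summands of products of Jacobians \cite[Corollary 1.4]{SS}. The same is then true of any $X$ that satisfies $(J_\ell)$ for all $\ell$.

\section{Preliminaries on supersingular abelian varieties}\label{sec:prelim}

\subsection{Maximal abelian varieties}
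Fix $q$ and set
\[k=\bigcup_{(r,2p)=1}\F_{q^r},\qquad k'=k\cdot\F_{q^2}.\]
These fields are infinite, and $[k':k]=2$. Let $E$ be a maximal elliptic curve over $\F_{q^2}$; it exists by Honda--Tate theory. An abelian variety over $k'$ is \emph{maximal} if it is isogenous to a power of $E$. Equivalently, it has a maximal model over some $\F_{q^{2r}}\subset k'$.

Between maximal abelian varieties, all geometric homomorphisms of $\ell$-divisible groups commute with Frobenius. So, by Tate's theorem, two maximal abelian varieties (over $\F_{q^2}$ or over $k'$) with geometrically isomorphic $\ell$-divisible groups are related by an isogeny of degree prime to $\ell$.

\begin{lem}\label{lem:cm}
Let $X$ be a maximal abelian variety of dimension $g$ over $k'$. If $\End(X)\otimes\Z_p$ contains a finite \'etale $\Z_p$-algebra $R$ of rank $2g$, then $X$ satisfies $(J_p)$.
\end{lem}

\begin{proof}
Let $W=W(\ov{k})$, so that $R\otimes W=W^{2g}$. Frobenius permutes transitively the primitive idempotents belonging to each factor of $R$. Each of them therefore acts non-trivially on $H^1(X_{\ov{k}}/W)$, and hence with rank one. Choose a basis $x_1,\dots,x_{2g}$ of eigenvectors and set $e_i=x_i\otimes x_i^*\in H^2((X\times\wh{X})_{\ov{k}}/W)$. Then $c_1(\mc{P})=\sum e_i$ and $e_i^2=0$. The $W$-span of the classes $(r\times\id)^*c_1(\mc{P})$, for $r\in R$, contains every $e_i$. Thus
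\[c_1(\mc{P})^{2g-1}/(2g-1)!=\sum_i\prod_{j\neq i}e_j\]
lies in the $W$-span of the products of divisor classes defined over $k'$. The natural map $(H^{4g-2})^{F=p^{2g-1}}\otimes_{\Z_p} W\to H^{4g-2}$ is injective, so by faithful flatness this class lies in their $\Z_p$-span. By \cite[Theorem 5.2]{SS} for the set of primes $\{p\}$, its algebraicity implies that $X\times\wh{X}$ satisfies $(J_p)$.
\end{proof}

\begin{lem}\label{lem:alpha}
Let $X$ be an abelian variety over $k$ such that $X_{k'}$ is maximal. Then $I(\alpha_p,X)=\Hom(\alpha_p,X)$.
\end{lem}

\begin{proof}
We have $\Hom(\alpha_p,X_{k'})=\Hom(\alpha_p,X)\otimes_kk'$, so the trace is surjective and we may work over $k'$. Descend a given embedding $\alpha_p\subset X_{k'}$ to a field $\F_{p^{2f}}\subset k'$ over which $X$ is maximal. The isogeny $X\to X'=X/\alpha_p$ gives an inclusion $M=M(\wh{X})\subset M'=M(\wh{X'})$. Its cokernel has length one and is killed by $F$ and $V$. Since $F^{2f}=-p^f$, both modules are killed by $F^f+V^f$.

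Let $M_0'$ be the quotient of the Dieudonn\'e ring of $\F_{p^{2f}}$ by the ideal generated by $F^f+V^f$. It is free over $W(\F_{p^{2f}})$ with basis $V^{f-1},\dots,V,1,F,\dots,F^f$. Let $M_0\subset M_0'$ be the two-sided ideal generated by $F$ and $V$. The ring $M'_0[1/p]$ is a central simple $\Q_p$-algebra with simple module $M(E)[1/p]$. Hence $M_0\subset M'_0$ arises, in the same way as $M\subset M'$, from an isogeny $X_0\to X_0/\alpha_p$ of maximal abelian varieties of dimension $f$. Right multiplication by $W(\F_{p^{2f}})$ on $M_0$ shows that Lemma \ref{lem:cm} applies to $X_0$.

Sending $1$ to an element of $M'\setminus M$ defines a map $M'_0\to M'$ that carries $M_0$ into $M$ and induces an isomorphism $M'_0/M_0\to M'/M$. The corresponding map $X_0[p^\infty]\to X[p^\infty]$ identifies the two copies of $\alpha_p$. By Tate's theorem it is congruent modulo $p$ to a homomorphism $X_0\to X$. So $\alpha_p\to X$ factors through $X_0$, which satisfies $(J_p)$.
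\end{proof}

\subsection{Extensions and biextensions}

\begin{lem}\label{lem:extend}
Let $P'\subset P$ be commutative group schemes of finite type over $k$ with $P/P'\cong\alpha_p$, and let $u\colon P'\to J$ be a homomorphism to an abelian variety. Suppose that, over $\ov{k}$, the class $u^*\epsilon$ extends to $P$ for every $\epsilon\in\Ext^1(J,\alpha_p)$. Then $u$ extends to $P$.
\end{lem}

\begin{proof}
We must split the pushout $0\to J\to G\to\alpha_p\to 0$, where $G=(J\times P)/P'$. It splits if and only if the kernel of the $p$-operation on $\Lie G$ surjects onto $\Lie\alpha_p$, so we may work over $\ov{k}$. The hypothesis says that $\Ext^1(G,\alpha_p)\to\Ext^1(J,\alpha_p)$ is surjective.

The Dieudonn\'e modules of the $p$-primary torsion form an exact sequence $0\to\ov{k}\to N\to M\to0$ with $M=M(J)$. Write $N=M\oplus\ov{k}$ as a $W$-module. Then
\[F(x,c)=(Fx,\lambda_1(Fx)),\qquad V(x,c)=(Vx,\lambda_2(Vx))\]
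for $W$-linear maps $\lambda_1\colon FM\to\ov{k}$ and $\lambda_2\colon VM\to\ov{k}$. Both vanish on $pM$, because $FV=VF=p$.

Let $y\in FM\cap VM$ with $y\notin pM$. Then $\wt{M}=M+Wp^{-1}y$ is the Dieudonn\'e module of an extension of $J$ by $\alpha_p$. This extension comes from $G$. So there is a Dieudonn\'e module $\wt{N}\supset N$ mapping onto $\wt{M}$, with $\wt{N}/N$ killed by $F$ and $V$. If $z\in\wt{N}$ lifts $p^{-1}y$, then $Fz$ and $Vz$ lie in $N$, and
\[(y,\lambda_1(y))=FVz=VFz=(y,\lambda_2(y)).\]
Hence $\lambda_1$ and $\lambda_2$ have a common extension $\lambda\colon M/pM\to\ov{k}$. The map $x\mapsto(x,\lambda(x))$ is the required splitting.
\end{proof}

For homomorphisms $u\colon P\to J(C)$ and $v\colon Q\to J(C)$, let
\[\langle u,v\rangle\in\on{Biext}^1(P,Q;\mathbb{G}_m)\]
be the pullback of the Poincar\'e biextension. It is additive in $u$ and in $v$. We use two standard identifications \cite[Expos\'es VII and VIII]{SGA7}.
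\begin{itemize}
\item If $Q=\wh{X}$ is an abelian variety, this group is $\Hom(P,X)$, and $\langle u,v\rangle=\wh{v}u$.
\item If $Q=\alpha_p$, this group is $\Ext^1(P,\alpha_p)$. Every extension of $J(C)$ by $\alpha_p$ equals $\langle\id,v\rangle$ for some $v\colon\alpha_p\to J(C)$.
\end{itemize}

\section{Exact differential forms on curves in a surface}\label{sec:exact}

In this section, $S$ is a smooth projective connected surface over $\ov{\F}_p$, and $T$ is a line bundle on $S$ of finite order prime to $p$. For a closed subscheme $Y\subset S$, set
\[a_T(Y)=\dim\on{Ker}\big(F\colon H^1(Y,T)\to H^1(Y,T^p)\big).\]
Our aim is the following statement.

\begin{prop}\label{prop:lefschetz}
Assume that $a_T(S)=a_{T^{-1}}(S)$. Let $L$ be a sufficiently large multiple of an ample divisor, and let $L_0$ be any divisor. For all $n\gg0$, a general $C\in|L_0+nL|$ satisfies $a_T(C)=a_T(S)$.
\end{prop}

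Like Illusie's proof of the ordinarity of general complete intersections \cite{Ill}, the argument uses reducible divisors. Here their components need not be ordinary, and we have to study the first derivative of Frobenius.

A \emph{nodal curve} is a divisor $Z=\sum Z_i$ on $S$ with simple normal crossings. It is \emph{positive} if $H^i(S,K_S-Z)=H^i(S,T^j(-Z))=0$ for $i\leq1$ and all $j$. In that case
\begin{equation}\label{eq:positive}
H^0(S,K_S)\xrightarrow{\sim}H^0(Z,K_S),\qquad H^1(S,K_S)\hookrightarrow H^1(Z,K_S).
\end{equation}
The bundles $T^{\pm p}$ carry canonical connections. Let
\[\mc{E}^\pm(Z)\subset\Omega^\pm(Z)=\bigoplus_iH^0(Z_i,\Omega^1_{Z_i}\otimes T^{\pm p})\]
be the subspace of forms that are locally exact on every component. Let $\mc{E}^\pm(S)$ be the space of locally exact sections of $\Omega^1_S\otimes T^{\pm p}$.

If $(\xi_{ab})$ is a cocycle in $T$ with $\xi_{ab}^p=g_a-g_b$, the forms $dg_a$ glue. For $Y=S$ or $Y=Z_i$, this identifies the kernel of $F$ semilinearly with $\mc{E}^+(Y)$. On $Z_i$, the annihilator of the image of $F$ is the kernel of the Cartier operator, that is, $\mc{E}^-(Z_i)$. Both statements remain true for $Z$, because $F$ is bijective between the kernels of the maps $H^1(Z,-)\to\bigoplus H^1(Z_i,-)$. In particular,
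\[a_T(Z)=\dim\mc{E}^+(Z)=\dim\mc{E}^-(Z).\]

For $\omega\in\Omega^+(Z)$ and $\eta\in\Omega^-(Z)$, we define a sheaf $\mc{T}_Z(\omega,\eta)$ on $Z$. A local section is a tuple of local sections $b_i$ of $\Omega^1_S|_{Z_i}\otimes\Omega^1_{Z_i}$, viewed as bilinear forms, such that
\begin{align}
b_i(v_i,v_i)&=\omega_i(v_i)\eta_i(v_i)&&\text{along }Z_i,\label{eq:diag}\\
b_i(v_j,v_i)+b_j(v_i,v_j)&=\omega_j(v_j)\eta_i(v_i)+\omega_i(v_i)\eta_j(v_j)&&\text{on }Z_i\cap Z_j\ (i\neq j).\label{eq:node}
\end{align}
Here $v_i$ denotes any tangent vector to $Z_i$. Two sections differ by a tuple of $2$-forms that agree at the nodes. So $\mc{T}_Z(\omega,\eta)$ is a torsor under $K_S|_Z$. Let $\delta_Z(\omega,\eta)\in H^1(Z,K_S)$ be its class.

The map $\delta_Z$ is bilinear and commutes with restriction to subcurves. It vanishes if $\omega$ is the restriction of a regular form $\lambda$ on $S$, since then $b_i=\lambda\otimes\eta_i$ is a section. The same holds for $\eta$.

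For $h\in H^0(S,\mc{O}(Z))$, we use adjunction and the trace on $H^1(Z,\omega_Z)$ to define
\[Q_h(\omega,\eta)=\on{Tr}\big(h\cdot\delta_Z(\omega,\eta)\big).\]
We record three properties.
\begin{itemize}
\item[(Q1)] If $Z=Z'+Z''$ and $h=h'f''$, where $f''$ is an equation of $Z''$, then $Q_h(\omega,\eta)=Q_{h'}(\omega|_{Z'},\eta|_{Z'})$.
\item[(Q2)] If $Q_h(\omega,\eta)=0$ for all $h$, then $\delta_Z(\omega,\eta)$ comes from $H^1(S,K_S)$. Indeed, its image in $H^2(S,K_S-Z)$ vanishes by Serre duality.
\item[(Q3)] Restrict all the $Q_h$ to a fixed pair of subspaces, and suppose that $Q_{h_0}$ has maximal rank there. If $\omega$ and $\eta$ lie in its left and right kernels, then $Q_h(\omega,\eta)=0$ for all $h$. Otherwise $Q_{h_0}+sQ_h$ would have larger rank for general $s$.
\end{itemize}

\begin{lem}\label{lem:derivative}
Let $Z$ be a positive nodal curve and let $h\in H^0(S,\mc{O}(Z))$. For general $C\in|Z|$, the number $a_T(C)$ is at most the corank of $Q_h$ on $\mc{E}^+(Z)\times\mc{E}^-(Z)$.
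\end{lem}

\begin{proof}
Let $f$ be an equation of $Z$, and consider the family $f+sh=0$ over $\ov{\F}_p[[s]]$. By positivity, the modules $H^1(T)$ and $H^1(T^p)$ of this family are free and commute with base change. Write the linearized Frobenius as $\Phi_0+s\Phi_1+\cdots$. Its generic corank is at most that of $\Phi_1\colon\on{Ker}\Phi_0\to\on{Coker}\Phi_0$. By semicontinuity, it suffices to identify this map with $\pm Q_h$.

Let $\xi\in\on{Ker}\Phi_0$ correspond to $\omega\in\mc{E}^+(Z)$. Lifting cochains to $S$, we can write $\xi_{ab}^p=g_a-g_b+fr_{ab}$, where $dg_a$ restricts to $\omega$. Modulo $s^2$, the $p$-th power of any lift of $\xi$ to the family is $(\xi_{ab}^p)$. Since $f=-sh$ on the family, $\Phi_1(\xi)$ is represented by $(-hr_{ab})$.

On the other hand, $dg_a-dg_b=-r_{ab}\,df$ along $Z$. For $\eta\in\mc{E}^-(Z)$, the tensors $dg_a\otimes\eta$ are local sections of $\mc{T}_Z(\omega,\eta)$, with differences $-r_{ab}\,df\otimes\eta$. Hence $Q_h(\omega,\eta)=\pm\on{Tr}(hr_{ab}\eta)$, as required.
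\end{proof}

\begin{lem}\label{lem:perfect}
Let $Z=Z_0+Z_1$ be a nodal curve, with $Z_0$ smooth and connected and $Z_1$ positive. Assume that no non-zero $b\in H^0(Z_0,\Omega^1_S\otimes\Omega^1_{Z_0})$ satisfies $b(v_1,v_0)=0$ at all points of $Z_0\cap Z_1$. Then, for general $h\in H^0(S,\mc{O}(Z))$, the form $Q_h$ is perfect on $\mc{E}^+(Z_0)\times\mc{E}^-(Z_0)$, where forms are extended by zero to $Z$.
\end{lem}

\begin{proof}
If not, (Q3) and (Q2) give non-zero forms $\omega,\eta$ supported on $Z_0$ such that $\delta_Z(\omega,\eta)$ comes from $S$. This class vanishes on $Z_1$, so it is zero by \eqref{eq:positive}. Choose a global section of $\mc{T}_Z(\omega,\eta)$. On $Z_1$ it is a section of $K_S$, and by \eqref{eq:positive} we may assume that it vanishes there. By \eqref{eq:node} and the hypothesis, it vanishes on $Z_0$ too. Then \eqref{eq:diag} gives $\omega\eta=0$, a contradiction.
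\end{proof}

The hypothesis on $b$ is an open condition on $(Z_0,Z_1)$. It holds as soon as $Z_1$ passes through $h^0(Z_0,\Omega^1_S\otimes\Omega^1_{Z_0})$ general points of $Z_0$ in general directions.

\begin{proof}[Proof of Proposition \ref{prop:lefschetz}]
We take $L$ so large that it separates $p$-jets, that $K_S\cdot L<L^2$, and that nodal curves in $|rL|$ are positive for all $r\geq1$. Throughout, $n$ is large. Let $a(n)=a_T(C)$ for general $C\in|L_0+nL|$. By positivity, $\mc{E}^\pm(S)$ injects into $\mc{E}^\pm(C)$.

For general $D\in|L|$, Lemma \ref{lem:perfect} applies to $(Z_0,Z_1)=(D,C)$. Lemma \ref{lem:derivative} then gives $a(n+1)\leq a(n)$. So $a(n)$ is eventually equal to a constant $a$. Fix $n$ in this range and a general $C\in|L_0+nL|$.

Suppose first that $a_T(D)=0$ for general $D\in|L|$. Apply the two lemmas with $Z_0=C$ and with $Z_1$ a sum of many general members of $|L|$. We get $a=0$, and we are done.

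From now on, assume that $a_T(D)>0$. Let $\omega\in\mc{E}^+(C)$ and $\eta\in\mc{E}^-(C)$. We will show that $\omega\in\mc{E}^+(S)$ or $\eta\in\mc{E}^-(S)$. It follows that one of the inclusions $\mc{E}^\pm(S)\subset\mc{E}^\pm(C)$ is an equality, which proves the proposition.

\smallskip
\emph{Step 1: extending $\omega$ and $\eta$ to auxiliary curves.}
Let $U$ be the vector space of triples $t=(f_1,f_2,h)$ with $f_1,f_2\in H^0(S,L)$ and $h\in H^0(S,C+2L)$. Set $D_i=\{f_i=0\}$ and $D_t=D_1+D_2$. For general $t$, the form $Q_h$ of $C+D_t$ is perfect on $\mc{E}^+(D_t)\times\mc{E}^-(D_t)$. Indeed, by (Q1) and Lemma \ref{lem:perfect}, this holds for a suitable $h=h_1f_2+h_2f_1$.

Hence the two kernels of $Q_h$ on $\mc{E}^+(C+D_t)\times\mc{E}^-(C+D_t)$ inject into $\mc{E}^\pm(C)$. By Lemma \ref{lem:derivative} they have dimension at least $a$, so these injections are bijective. Thus there are unique $\omega_t\in\mc{E}^+(D_t)$ and $\eta_t\in\mc{E}^-(D_t)$ such that $(\omega,\omega_t)$ and $(\eta,\eta_t)$ lie in the kernels. They depend rationally on $t$.

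Now let $(t,t')\in U^2$ be general and let $Z=C+D_t+D_{t'}$. By (Q1), the section $hf_1'f_2'+h'f_1f_2$ gives the form $Q_h+Q_{h'}$ on $\mc{E}^+(Z)\times\mc{E}^-(Z)$. It has corank $a$, which is the least possible by Lemma \ref{lem:derivative}. Its kernels contain $(\omega,\omega_t,\omega_{t'})$ and $(\eta,\eta_t,\eta_{t'})$. By (Q3) and (Q2), the torsor $\mc{T}_Z$ of this pair is the restriction of a $K_S$-torsor $\mc{T}$ on $S$.

By \eqref{eq:positive}, the class of $\mc{T}$ is determined by $\delta_C(\omega,\eta)$, so it is independent of $(t,t')$. Fix an isomorphism $\mc{T}|_C\cong\mc{T}_C(\omega,\eta)$. By \eqref{eq:positive} again, it extends uniquely over $C+D_t$ and over $Z$. In particular, its extensions over $D_t$ and $D_{t'}$ are compatible at $D_t\cap D_{t'}$.

\smallskip
\emph{Step 2: three curves through a point.}
Consider tuples $(x,t^1,t^2,t^3)\in S\times U^3$ such that $x$ lies on the first component of each $D_{t^i}$. They form a vector bundle over $S$, which dominates $U^2$ under each of the three projections. So Step 1 applies to every pair $(t^i,t^j)$ in a general tuple.

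Choose non-zero tangent vectors $v_1,v_2,v_3$ to the three curves at $x$, with $v_1+v_2+v_3=0$. A point of the fiber $\mc{T}_x$ gives bilinear forms $b_1,b_2,b_3$ at $x$ that satisfy \eqref{eq:diag} and, pairwise, \eqref{eq:node}. Adding these six equations gives
\[0=\sum_ib_i(v_1+v_2+v_3,v_i)=\Big(\sum_i\omega_{t^i}(v_i)\Big)\Big(\sum_i\eta_{t^i}(v_i)\Big).\]
By irreducibility, one of the two factors vanishes identically. Exchanging $T$ and $T^{-1}$ if necessary, we may assume that it is the first.

Take $x$ to be the generic point of $S$, and fix general $t^1,t^2$ defined over the function field. Let $\lambda$ be the rational section of $\Omega^1_S\otimes T^p$ with $\lambda(v_i)=\omega_{t^i}(v_i)$ for $i=1,2$. The vanishing of the first factor says that $\omega_t|_{D_1}=\lambda|_{D_1}$ for general $t$. Exchanging $f_1$ and $f_2$ does not change $\omega_t$, so also $\omega_t|_{D_2}=\lambda|_{D_2}$.

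\smallskip
\emph{Step 3: $\lambda$ belongs to $\mc{E}^+(S)$.}
A general $D\in|L|$ meets any given curve at general points and in general directions. Since $\lambda|_D$ is regular, $\lambda$ has no poles.

Write $\lambda=A\,dy+B\,dz$ in local coordinates at a general point, using a horizontal trivialization of $T^p$. Since $L$ separates $p$-jets and $\lambda|_D$ is exact, the coefficient of $y^{p-1}dy$ in the restriction of $\lambda$ to any germ $z=\phi(y)$ is zero. For $\phi=\epsilon y^{p-1}$, the part of this coefficient that is linear in $\epsilon$ is $(\partial_zA-\partial_yB)(0)\,\epsilon$. So $\lambda$ is closed. Its image under the Cartier operator restricts to zero on a general $D$, and is therefore zero.

\smallskip
\emph{Step 4: $\omega=\lambda|_C$.}
Suppose that $\omega'=\omega-\lambda|_C$ is non-zero. Fix general $D_1,D_2$ and a non-zero $\eta'\in\mc{E}^-(D_1)$. On $Z=C+D_1+D_2$, for general $h$ and hence for all $h$, we have
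\[Q_h\big((\omega',0,0),(0,\eta',0)\big)=Q_h\big((\omega,\omega_t),(0,\eta',0)\big)=0.\]
By (Q2), the torsor of the pair on the left comes from $S$. It is trivial on $C$, so it is trivial by \eqref{eq:positive}. Choose a global section. By \eqref{eq:diag} and \eqref{eq:positive}, its components on $C,D_1,D_2$ are restrictions of $2$-forms $\kappa_0,\kappa_1,\kappa_2$ on $S$.

By \eqref{eq:node}, $\kappa_0-\kappa_2$ vanishes on $C\cap D_2$, and $\kappa_1-\kappa_2$ vanishes on $D_1\cap D_2$. Both sets have more than $K_S\cdot L$ points, so $\kappa_0=\kappa_1=\kappa_2$. Now \eqref{eq:node} shows that $\omega'$ or $\eta'$ vanishes at each point of $C\cap D_1$. But the general curve $D_1$ avoids the zeros of $\omega'$, and $\eta'$ has at most $(K_S+L)\cdot L<C\cdot L$ zeros. This is a contradiction.
\end{proof}

\section{Infinitesimal subgroups and the direct summand property}\label{sec:infinitesimal}

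We first use Proposition \ref{prop:lefschetz} to replace a linear combination of curves by a single curve whose Jacobian has as few copies of $\alpha_p$ as possible. We then deduce Proposition \ref{prop:thicken}.

Let $m$ be prime to $p$. If $\mu_m$ acts on a commutative group scheme $P$, let $a_i(P)$ be the dimension of the part of weight $i\in\Z/m$ of the kernel of the $p$-operation on $\Lie P$. Thus $\sum_ia_i(P)=\dim\Hom(\alpha_p,P)$.

\begin{prop}\label{prop:merge}
Over an infinite ground field $k_0$, let $Y$ be an abelian variety with an action of $\mu_m$, and let $P\subset Y$ be a connected stable subgroup scheme. Suppose given finitely many curves $C_j$, homomorphisms $u_j\colon P\to J(C_j)$, and integers $n_j$.

Then there exist a geometrically connected curve $C$ with an action of $\mu_m$, an equivariant homomorphism $u\colon P\to J(C)$, a curve $C_0$, and a homomorphism $u_0\colon P\to J(C_0)$ with the following properties.
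\begin{enumerate}
\item Over $\ov{\F}_p$, we have $\langle u,u\rangle=\sum_jn_j\sum_{\zeta\in\mu_m}\langle u_j\zeta,u_j\zeta\rangle+p\langle u_0,u_0\rangle$.
\item The map $\Lie u$ is injective, and $a_i(J(C))=a_i(P)$ for every $i$ such that $a_i(P)=a_{-i}(P)$.
\end{enumerate}
\end{prop}

\begin{proof}
We place the curves $C_j$ on a surface whose Picard scheme has Lie algebra $\Lie P$. The construction is a variant of that of Godeaux--Serre and Raynaud \cite{Ray}.

Let $A$ be the product of $Y$ and of the abelian varieties of maps $\mu_m\to J(C_j)$. Then $P$ embeds equivariantly in $A$, and every $u_j$ extends to $A$. Let $A\to\wh{Z}$ be the quotient by a stable abelian subvariety complementary to $P_{\mathrm{red}}$. The map $P\to\wh{Z}$ is surjective, with finite kernel $H$. So $A\to\wh{Z}\times A/P$ is an isogeny with kernel $H$. Its dual $Z\times Z'\to\wh{A}$ is a torsor under the Cartier dual $G$ of $H$. The group $G$ acts on $Z$ by translations, and this extends to an action of $\Gamma=G\rtimes\mu_m$.

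The pullback of the Poincar\'e biextension of $\wh{A}\times P$ to $(Z\times Z')\times P$ comes from $Z\times P$. The biextension of $Z\times P$ thereby acquires a $G$-linearization. Consequently, any $G$-torsor $\wt{S}\to S$ with a $G$-map $\wt{S}\to Z$ determines a line bundle on $S\times P$ that is multiplicative in $P$. For projective $S$, this gives a homomorphism $P\to\bPic_S$, functorial in the data. Its restriction to $H$ is the map defined by the torsor.

Choose Albanese maps $C_j\to\wh{J(C_j)}\to\wh{A}$ along which $P$ pulls back by $u_j$. They exist because a geometrically connected curve over a finite field has a divisor of degree $1$. Pulling back $Z\times Z'\to\wh{A}$ gives $G$-torsors over the $C_j$, with $G$-maps to $Z$, whose associated homomorphisms are the $u_j$. Extending the structure group, we get a $\Gamma$-torsor $\wt{C}\to\coprod C_j$ with a $\Gamma$-map to $Z$.

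Embed $\wt{C}$ equivariantly in $\P(V)$, for a representation $V$ of $\Gamma$. After adding copies of the regular representation to $V$, the action of $\Gamma$ on $\Pi=Z\times\P(V)$ is free outside a subset of codimension at least $3$. The quotient of the free locus is a smooth open subset of the projective variety $\Pi/\Gamma$, and it contains $\coprod C_j$. By Bertini's theorem for hypersurfaces containing a smooth curve \cite{KA}, this open subset contains a smooth surface $S_0\supset\coprod C_j$ that is a complete intersection of ample divisors in $\Pi/\Gamma$. Let $\wt{S}\subset\Pi$ be its preimage and set $S=\wt{S}/G$. Then $S\to S_0$ is a $\mu_m$-torsor, each $C_j$ lifts to $S$, and the equivariant map $P\to\bPic_S$ restricts to $u_j$ on $C_j$.

Kodaira vanishing holds on the product $\Pi$ of an abelian variety and a projective space. The Koszul complex therefore gives $H^i(\wt{S},\mc{O})=H^i(Z,\mc{O})$ for $i\leq1$. The case $i=0$ shows that $S$ is geometrically connected and that the kernel of $\bPic_S\to\bPic_{\wt{S}}$ is $H$. Comparing with $0\to H\to P\to\wh{Z}\to0$, we find that
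\[P\cong\bPic_S\times_{\bPic_{\wt{S}}}\wh{Z}.\]
The case $i=1$ now gives $\Lie P=H^1(S,\mc{O}_S)$. Under this identification, the $p$-operation is Frobenius. The pushforward of $\mc{O}_S$ to $S_0$ is $\bigoplus_{i\in\Z/m}T^i$ for an $m$-torsion line bundle $T$, and $a_i(P)=a_{T^i}(S_0)$.

Let $L'$ be a sufficiently large multiple of an ample divisor on $S_0$, and let $n\gg0$. Let $C,C_0\subset S$ be the preimages of general members of $|\sum n_jC_j+npL'|$ and of $|nL'|$. They can be chosen over $k_0$, since $k_0$ is infinite. Define $u$ and $u_0$ by restriction. Property (2) follows from Proposition \ref{prop:lefschetz} and the vanishing of $H^1(S,\mc{O}(-C))$.

For (1), we use the Deligne pairing $\langle\mc{L},\mc{M},\mc{N}\rangle$ of three line bundles on a relative surface \cite{Elk,Duc}. It is a multi-additive functor. For $\mc{N}=\mc{O}(D)$ it is isomorphic, compatibly with additivity, to the pairing $\langle\mc{L}|_D,\mc{M}|_D\rangle$ on $D$. Inserting our line bundle on $S\times P$ in the first two arguments gives a homomorphism
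\[\on{Pic}(S_{\ov{\F}_p})\to\on{Biext}^1(P_{\ov{\F}_p},P_{\ov{\F}_p};\mathbb{G}_m).\]
On a smooth curve $D$, the pairing of line bundles of degree zero is the Poincar\'e biextension, up to a universal sign \cite[\S1.3]{Del}. So, up to this sign, $\mc{O}(D)$ is sent to $\langle u_D,u_D\rangle$, where $u_D\colon P\to J(D)$ is restriction. Now (1) follows from the linear equivalence $C\sim\sum_jn_j\sum_\zeta\zeta C_j+pC_0$.
\end{proof}

\begin{prop}\label{prop:thicken}
Let $X$ be an abelian variety over $k$ such that $X_{k'}$ is maximal. Let $P\subset X$ be a connected subgroup scheme and let $\beta\colon P\to X$ be a homomorphism. If $\beta|_{P_{\mathrm{red}}}\in I(P_{\mathrm{red}},X)$, then $\beta\in I(P,X)$.
\end{prop}

\begin{proof}
The finite group $P/P_{\mathrm{red}}$ is a successive extension of copies of $\alpha_p$. By induction, we may assume that there is $P'\subset P$ with quotient $\alpha_p$ such that $\beta|_{P'}=\wh{v}_1u_1$, for some $u_1\colon P'\to J(C_1)$ and $v_1\colon\wh{X}\to J(C_1)$.

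Apply Proposition \ref{prop:merge}, with $m=1$, to the group $P'\times\wh{X}$ and to the homomorphisms
\begin{equation}\label{eq:three}
(u_1,v_1),\quad(u_1,0),\quad(0,v_1),\qquad\text{with coefficients }1,\,-1,\,-1.
\end{equation}
We obtain $(u,v)\colon P'\times\wh{X}\to J(C)$, bijective on $\Hom(\alpha_p,-)$, and $(u_0,v_0)$ such that
\begin{equation}\label{eq:pairings}
\langle u,u\rangle=p\langle u_0,u_0\rangle,\qquad\wh{v}u=\beta|_{P'}+p\,\wh{v}_0u_0.
\end{equation}

Over $\ov{k}$, every $\epsilon\in\Ext^1(J(C),\alpha_p)$ is of the form $\langle\id,ux+vy\rangle$, with $x\colon\alpha_p\to P'$ and $y\colon\alpha_p\to\wh{X}$. Let $\epsilon_y\in\Ext^1(X,\alpha_p)$ correspond to $y$. Since $p$ kills $\Ext^1(P',\alpha_p)$, we deduce from \eqref{eq:pairings} that
\[u^*\epsilon=\langle u,ux\rangle+\langle u,vy\rangle=(\beta^*\epsilon_y)|_{P'}.\]
By Lemma \ref{lem:extend}, $u$ extends to $\wt{u}\colon P\to J(C)$.

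Multiplication by $p$ maps $P$ into $P'$. The homomorphism $\beta+\wh{v}_0u_0\circ p-\wh{v}\wt{u}$ is therefore defined on $P$, and it vanishes on $P'$. So it factors through $\alpha_p$, and lies in $I(P,X)$ by Lemma \ref{lem:alpha}. Its last two terms also lie in $I(P,X)$. Hence so does $\beta$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

From now on, $m=q+1$. Let $\zeta$ generate $\mu_m(k')$. The Galois group of $k'/k$ sends $\zeta$ to $\zeta^{-1}\neq\zeta$. Let $K$ be the $m$-th cyclotomic field, with ring of integers $\Z[\zeta]$, and let $K^+$ be its maximal real subfield. A character of $\mu_m$ is \emph{primitive} if it is injective.

Let $\mc{C}$ be the class of abelian varieties $X$ over $k$, with an action of $\mu_m$, such that $X_{k'}$ is maximal and is killed by $\Phi_m(\zeta)$, where $\Phi_m$ is the cyclotomic polynomial. The \emph{rank} of $X$ is $2\dim X/[K:\Q]$. It is the multiplicity of each primitive character in $M(X)$.

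\begin{lem}\label{lem:C}
Let $X\in\mc{C}$.
\begin{enumerate}
\item If $X_{k'}$ satisfies $(J_p)$, then so does $X$.
\item If $X$ has rank one, then it satisfies $(J_p)$.
\item If $X\neq0$, then $X$ has a stable abelian subvariety with quotient of rank one.
\end{enumerate}
\end{lem}

\begin{proof}
(1) As $K$ is unramified at $p$, there is $e\in\Z[\zeta]$ such that $e+\ov{e}$ is an integer prime to $p$. If an integer $c$ lies in $I(X_{k'},X_{k'})$, so does $ce$. Its trace $c(e+\ov{e})$ then lies in $I(X,X)$.

(2) Apply Lemma \ref{lem:cm} with $R=\Z[\zeta]\otimes\Z_p$, and then (1).

(3) Descend $X$ to some $\F_{q^r}\subset k$ such that its Frobenius $\pi$ satisfies $\pi^2=-q^r$. We have $\pi\zeta=\zeta^{-1}\pi$. So the quaternion algebra $\mc{B}=(K/K^+,-q^r)\cong(K/K^+,-q)$ acts on $X_{k'}$ up to isogeny. Let $\mc{D}=\End(E)_\Q$, the quaternion algebra over $\Q$ ramified at $p$ and $\infty$.

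We claim that $\mc{B}\cong\mc{D}\otimes K^+$. Both are ramified at all real places. Write $q=p^f$. Then $p$ has order $2f$ modulo $m$, and $p^f\equiv-1$. So the places of $K^+$ above $p$ have degree $f$ and are inert in $K$, and there both algebras have invariant $f/2$. Both are split at every other finite place that is unramified in $K$. At most one finite place of $K^+$ ramifies in $K$, so the claim follows from reciprocity.

Thus $\Hom(E,X_{k'})_\Q$ is a module over $\mc{B}\otimes_\Q\mc{D}^{\mathrm{op}}\cong\on{Mat}_4(K^+)$. Its submodules correspond to the abelian subvarieties of $X_{k'}$ that are stable under $\zeta$ and $\pi$, that is, to the stable abelian subvarieties of $X$. A simple quotient has dimension $4[K^+:\Q]$ over $\Q$. It corresponds to a quotient of $X$ of dimension $[K^+:\Q]$, hence of rank one.
\end{proof}

For an abelian variety $B$ with an action of $\mu_m$, let $\mc{G}(B)$ be the summand of the local-local part of $B[p^\infty]$ on which $\mu_m$ acts through primitive characters. The next lemma is the rank one case of the parity argument of Ulmer \cite[Proposition 2.1]{Ulm}, applied to $\mc{G}(B)$ instead of $\ell$-adic cohomology.

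\begin{lem}\label{lem:force}
Let $B$ be an abelian variety over $\F_{q^r}$, with $r$ odd, equipped with an action of $\mu_m$. If every primitive character has multiplicity one in $M(\mc{G}(B))$, then the Frobenius endomorphism $\pi$ satisfies $\pi^2=-q^r$ on $\mc{G}(B)$.
\end{lem}

\begin{proof}
Write the geometric isocrystal of $\mc{G}(B)$ as a sum of eigenlines $N_\chi$. An invariant polarization of $B$ induces a non-degenerate alternating form on each plane $N_\chi\oplus N_{\chi^{-1}}$, and $\pi$ multiplies this form by $q^r$. Since $q^r\equiv-1\pmod m$, the map $\pi$ exchanges the two lines. So it has trace $0$ and determinant $q^r$ on the plane.
\end{proof}

\begin{prop}\label{prop:induction}
Every $X\in\mc{C}$ satisfies $(J_p)$.
\end{prop}

\begin{proof}
We use induction on the rank. By Lemma \ref{lem:C}, there is an exact sequence $0\to X'\to X\to X''\to0$ in $\mc{C}$ with $X''$ of rank one, and we may assume that $X'$ and $X''$ satisfy $(J_p)$. Let $X^-$ be $X'\times X''$ with the action of $\mu_m$ inverted, and set
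\[A=X\times X^-,\qquad A'=X'\times X^-,\qquad Y=A\times\wh{A}.\]
Here $\mu_m$ acts on $\wh{A}$ by the inverse transpose. The subvariety $A'\subset A$ satisfies $(J_p)$, and $A/A'$ has rank one. Let $\rho$ be the rank of $A$. By Lemma \ref{lem:C}(1), it suffices to prove $(J_p)$ for $Y_{k'}$.

\smallskip
\emph{Step 1: $a_i(Y)=a_{-i}(Y)$ for all $i$.}
By construction, opposite weights have the same multiplicity in $\Lie A$. The Hodge filtration of $H^1_{\mathrm{dR}}(A)$ then shows that each primitive weight has multiplicity $\rho$ in $\Lie Y$. Let $N=M(Y)/p$. Each primitive weight has multiplicity $2\rho$ in $N$, and multiplicity $\rho$ in both $VN$ and $FN$. Hence $FN\cap VN$ and $N/(FN+VN)$ have the same multiplicities.

These two spaces are also dual to each other, because $Y\cong\wh{Y}$ equivariantly. So their multiplicities are invariant under $i\mapsto-i$. The claim follows, since $N/(FN+VN)$ is the Dieudonn\'e module of the sum of all copies of $\alpha_p$ in $Y$.

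\smallskip
\emph{Step 2: construction of a curve.}
Let $n=\dim Y$, and let $\iota\colon P\to A$ be the inclusion of $P=A'+A[p^n]$. Choose an integer $c\in I(A',A')$ prime to $p$. By Proposition \ref{prop:thicken}, we have $c\iota=\wh{v}_1u_1$ for some $u_1\colon P\to J(C_1)$ and $v_1\colon\wh{A}\to J(C_1)$.

Apply Proposition \ref{prop:merge}, now with $m=q+1$, to $P\times\wh{A}\subset Y$ and to the homomorphisms \eqref{eq:three}. We get a Jacobian $J$ over $k$ with an action of $\mu_m$, and an equivariant homomorphism $w=(u,v)\colon P\times\wh{A}\to J$, such that
\[\wh{v}u=mc\,\iota+p\,\wh{v}_0u_0,\qquad\wh{v}v=p\,\wh{v}_0v_0.\]
The group $P\times\wh{A}$ contains $Y[p^n]$, so its Lie algebra is $\Lie Y$. By Step 1, we have $a_i(J)=a_i(Y)$ for all $i$. As $\Lie w$ is injective, $w$ embeds $Y[p^n]$ in $\mc{G}=\mc{G}(J)$.

Pull back the Weil pairing of $J[p]$ to $Y[p]=A[p]\times\wh{A}[p]$. By the two formulas above, it is trivial on $\wh{A}[p]\times\wh{A}[p]$ and perfect on $A[p]\times\wh{A}[p]$. It is therefore perfect, and $w(Y[p])$ is a direct summand of $\mc{G}[p]$. Its complement is local-local and contains no copy of $\alpha_p$, because $a_i(J)=a_i(Y)$. So the complement is zero, and $\mc{G}$ has the same height as $Y[p^\infty]$. We conclude that $w$ induces an equivariant isomorphism
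\begin{equation}\label{eq:truncation}
Y[p^n]\xrightarrow{\sim}\mc{G}[p^n].
\end{equation}

\smallskip
\emph{Step 3: $\mc{G}$ comes from an abelian subvariety.}
Descend all the data to some $\F_{q^r}\subset k$ over which $\pi^2=-q^r$ on $Y$. Let $B=J/w(A'\times\wh{A})$. Then $\mc{G}$ is equivariantly isogenous to $(A'\times\wh{A})[p^\infty]\times\mc{G}(B)$. By \eqref{eq:truncation}, each primitive character has multiplicity $2\rho$ in $M(\mc{G})$, whereas $A'\times\wh{A}$ has rank $2\rho-1$. So Lemma \ref{lem:force} applies to $B$, and $\pi^2=-q^r$ on all of $\mc{G}$.

Let $Y_1$ be the largest abelian subvariety of $J_{k'}$ killed by both $\pi^2+q^r$ and $\Phi_m(\zeta)$. Then $Y_1[p^\infty]\supset\mc{G}$. Conversely, $Y_1$ is maximal, so $Y_1[p^\infty]$ is local-local and is contained in $\mc{G}$. Thus $Y_1[p^\infty]=\mc{G}$ is a direct summand of $J[p^\infty]$. By Tate's theorem, some homomorphism $J_{k'}\to Y_1$ restricts to an isogeny of $Y_1$ of degree prime to $p$. Hence $Y_1$ satisfies $(J_p)$.

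Finally, over an algebraically closed field, a supersingular $p$-divisible group of height $2n$ is determined up to isomorphism by its $p^n$-torsion \cite[Theorem 1.2]{NV}. By \eqref{eq:truncation}, the maximal abelian varieties $Y_1$ and $Y_{k'}$ have geometrically isomorphic $p$-divisible groups. They are therefore related by an isogeny of degree prime to $p$, and $Y_{k'}$ satisfies $(J_p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Let $X$ be maximal of dimension $g$ over $\F_{q^2}$. For $\ell\neq p$, there is an isogeny $E^g\to X$ of degree prime to $\ell$, so $X$ satisfies $(J_\ell)$.

The Weil restriction $A=\on{Res}_{k'/k}(X_{k'}\otimes_\Z\Z[\zeta])$ belongs to $\mc{C}$, and $X_{k'}$ is a direct summand of $A_{k'}$. By Proposition \ref{prop:induction}, $X_{k'}$ satisfies $(J_p)$. So $X$ satisfies $(J_p)$ over a finite extension of $\F_{q^2}$ inside $k'$. The degree of this extension is prime to $p$, and taking the trace shows that $X$ satisfies $(J_p)$. Thus $X$ satisfies $(J_\ell)$ for every prime $\ell$, which proves (1).

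(2) A supersingular abelian variety over $\ov{\F}_p$ has a model over some $\F_{q^2}$ with Frobenius endomorphism $q$. The quadratic twist of this model is maximal, so (1) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tate}]
Over $\F_{q^2}$ and its finite extensions, part (1) and the integrality of $\ch(\mc{P})$ follow from Theorems \ref{thm:main} and \ref{thm:SS}. On a maximal model, the Frobenius endomorphism acts on $H^{2g-2}$ by $q^{2g-2}$. So all $\ell$-adic and crystalline Tate classes of this degree over $\ov{\F}_p$ are defined over $\F_{q^2}$. This gives the same statements over $\ov{\F}_p$.

For the last assertion we may work over a finite field, where $c_1(L)$ is symmetric up to torsion. The Fourier transform $\mc{F}$ and its inverse preserve integral classes, because $\ch(\mc{P})$ is integral. By \cite{Bea}, the integral class $\gamma=\mc{F}(c_1(L))$ has dimension one, and $\mc{F}(c_1(L)^i/i!)=\pm\gamma^{*i}/i!$. The latter is integral, since cycles of positive dimension have divided powers for the Pontryagin product \cite{MP}.
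\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curve}]
Let $\theta$ be the polarization and $g=\dim X$. By Corollary \ref{cor:tate}, the class $\theta^{g-1}/(g-1)!$ is represented by a cycle $\sum n_j(f_j)_*[C_j]$ with $n_j\in\Z$. Set $u_j=f_j^*\colon\wh{X}\to J(C_j)$. Matsusaka's formula gives $\sum n_j\wh{u}_ju_j=\pm\varphi_\theta^{-1}$; see the proof of \cite[Proposition 3.4]{SS}.

Apply Proposition \ref{prop:merge} with $m=1$ and $P=\wh{X}$. We obtain a connected curve $C$ and $u\colon\wh{X}\to J(C)$ such that $\wh{u}u$ is an isogeny of degree prime to $p$. If $B=J(C)/u(\wh{X})$, then $J(C)\to X\times B$ is an isogeny of degree prime to $p$. Since $J(C)$ and $X$ have the same $a$-number, $B$ contains no copy of $\alpha_p$. So $B$ is ordinary.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACM} J. Achter and S. Casalaina-Martin, \emph{Putting the $p$ back in Prym}, arXiv:2312.13263.

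\bibitem{Bea} A. Beauville, \emph{Quelques remarques sur la transformation de Fourier dans l'anneau de Chow d'une vari\'et\'e ab\'elienne}, Lecture Notes in Math. 1016, Springer, 1983.

\bibitem{BdGF} T. Beckmann and O. de Gaay Fortman, \emph{Integral Fourier transforms and the integral Hodge conjecture for one-cycles on abelian varieties}, Compos. Math. 159 (2023).

\bibitem{Del} P. Deligne, \emph{La formule de dualit\'e globale}, SGA 4, Expos\'e XVIII, Lecture Notes in Math. 305, Springer, 1973.

\bibitem{Duc} F. Ducrot, \emph{Cube structures and intersection bundles}, J. Pure Appl. Algebra 195 (2005).

\bibitem{Elk} R. Elkik, \emph{Fibr\'es d'intersections et int\'egrales de classes de Chern}, Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989).

\bibitem{EdGFS} P. Engel, O. de Gaay Fortman and S. Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

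\bibitem{ES} P. Engel and S. Schreieder, \emph{On the degree of subvarieties on abelian varieties}, arXiv:2606.31894.

\bibitem{SGA7} A. Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique} (SGA 7 I), Lecture Notes in Math. 288, Springer, 1972.

\bibitem{Ill} L. Illusie, \emph{Ordinarit\'e des intersections compl\`etes g\'en\'erales}, Progr. Math. 87, Birkh\"auser, 1990.

\bibitem{Kahn} B. Kahn, \emph{Divided powers on abelian varieties}, arXiv:2602.11135.

\bibitem{KA} S. Kleiman and A. Altman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra 7 (1979).

\bibitem{MP} B. Moonen and A. Polishchuk, \emph{Divided powers in Chow rings and integral Fourier transforms}, Adv. Math. 224 (2010).

\bibitem{NV} M.-H. Nicole and A. Vasiu, \emph{Minimal truncations of supersingular $p$-divisible groups}, Indiana Univ. Math. J. 56 (2007).

\bibitem{OAI} OpenAI, \emph{The rational Hodge conjecture for CM abelian varieties}, preprint, 2026, github.com/openai/math.

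\bibitem{PU} R. Pries and D. Ulmer, \emph{Every $BT_1$ group scheme appears in a Jacobian}, arXiv:2101.07946.

\bibitem{Ray} M. Raynaud, \emph{``$p$-torsion'' du sch\'ema de Picard}, Ast\'erisque 64 (1979).

\bibitem{SS} F. Scavia and F. Suzuki, \emph{On direct summands of products of Jacobians over arbitrary fields}, arXiv preprint, July 2025.

\bibitem{Sch} C. Schoen, \emph{An integral analog of the Tate conjecture for one-dimensional cycles on varieties over finite fields}, Math. Ann. 311 (1998).

\bibitem{Tate} J. Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. 2 (1966).

\bibitem{Ulm} D. Ulmer, \emph{$L$-functions with large analytic rank and abelian varieties with large algebraic rank over function fields}, Invent. Math. 167 (2007).

\bibitem{Voi} C. Voisin, \emph{Cycle classes on abelian varieties and the geometry of the Abel--Jacobi map}, arXiv preprint, 2022.

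\bibitem{WM} W. Waterhouse and J. Milne, \emph{Abelian varieties over finite fields}, Proc. Sympos. Pure Math. 20, Amer. Math. Soc., 1971.

\end{thebibliography}

\end{document}
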